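# An almost-linear-time efficient approximation scheme for weighted flow time and its ℓ_α norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $(1+\varepsilon)$-approximation for preemptive weighted flow time on one machine with running time $f(\varepsilon)\,n^{1+o(1)}\Lambda^{O(1)}$, where $\Lambda$ bounds $\log n$ and the bit length of the input numbers. In the previously known approximation scheme, the exponent of $n$ grows with $1/\varepsilon$. Our guarantee and running time hold uniformly for the weighted $\ell_\alpha$ norm of the flow times, for every $\alpha\ge1$.

## 1. Introduction

There are $n$ jobs. Job $j$ has an integer release date $r_j\ge0$, size $p_j\ge1$ and weight $w_j\ge1$. The jobs are scheduled preemptively on one machine. The flow time $F_j$ is the completion time of $j$ minus $r_j$. For rational $\alpha\ge1$ we minimize
$$\|F\|_\alpha=\Big(\sum_j w_jF_j^\alpha\Big)^{1/\alpha}.$$
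The case $\alpha=1$ is weighted flow time. Let $\Lambda\ge2$ bound both $\log_2(n\cdot\max_j\{r_j,p_j,w_j\})$ and the bit length of $\alpha$.

### Previous results

For $\alpha=1$, Batra, Garg and Kumar [5] gave an $O(1)$-approximation in pseudo-polynomial time. Feige, Kulkarni and Li [7] made the running time polynomial. Rohwedder and Wiese [10] obtained ratio $2+\varepsilon$, and Armbruster, Rohwedder and Wiese [1] obtained a PTAS. The table of that PTAS is indexed by up to $(2/\varepsilon)^{2/\varepsilon}$ numbers of pseudo-polynomial size, so the exponent of its running time grows with $1/\varepsilon$.

For fixed $\alpha>1$, the same authors [2] gave a polynomial-time algorithm whose ratio is at most $6+\varepsilon$ and tends to $2+\varepsilon$ as $\alpha\to\infty$. They also gave a quasi-polynomial approximation scheme for quasi-polynomially bounded inputs. These comparisons use the arXiv versions of [1, 2]; I have not seen the journal article [3].

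### New result

**Theorem 1.** There is a deterministic algorithm that, given an instance, $\alpha\ge1$ and $\varepsilon\in(0,1)$, finds a schedule whose value $\|F\|_\alpha$ is at most $1+\varepsilon$ times the optimum. Its running time is
$$f(\varepsilon)\cdot n\,\Lambda^{O(1)}\,(\log n\Lambda)^{2^{O(1/\varepsilon^2)}}\ \le\ f'(\varepsilon)\cdot n^{1+o(1)}\Lambda^{O(1)}.$$
The computable functions $f,f'$ do not depend on $\alpha$. The terms $O(1)$ and $o(1)$ depend on neither $\varepsilon$ nor $\alpha$.

This improves on the results above in three ways.

1. It is an *efficient* PTAS: the degree of the polynomial does not depend on $\varepsilon$. The problem is strongly NP-hard [8], so a fully polynomial scheme is impossible unless P = NP.
2. For fixed $\varepsilon$ and quasi-polynomially bounded numbers, it runs in time $n\cdot\mathrm{polylog}\,n$.
3. It achieves ratio $1+\varepsilon$ in polynomial time for every $\alpha$, with arbitrary input numbers and with $\alpha$ part of the input.

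The function $f$ is very large: it is triply exponential in $\mathrm{poly}(1/\varepsilon)$.

### Method and credit

Section 3 reduces the problem to a tree of local problems, each with a constant number $K$ of deadlines. It combines the laminar rounding of [5], the shifted grid of [10], and the idea from [2] of summarizing a subtree by its cost and one starting time. The small family of shifts resembles Chan's shifted quadtrees [6]. Rounding errors are controlled by a heavy-path decomposition [11].

The main new ingredient is an efficient scheme for the local problem (Sections 4–6), whose natural dynamic program has dimension $K$. We reduce it to a bounded number of one-dimensional problems of Lawler–Moore type [9]. As in [5], we create slack by buying a few extra jobs of favourable density.

### Conventions

We write $p(A)$ and $w(A)$ for total size and weight, and $A[m]=A\cap\{1,\dots,m\}$. The *density* of $j$ is $p_j/w_j$. To *guess* means to try all possibilities.

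Given a sequence of items, each of weight at most $\theta$, to *chunk it at scale $\theta$* means to cut it greedily into consecutive pieces of weight in $[\theta,2\theta)$. The last piece may be lighter.

An algorithm on $N\le n$ items is *fast* if it takes time $f\cdot(N+1)\Lambda^{O(1)}$, where $f$ depends only on the indicated parameters. All numbers that arise have $f(\varepsilon)\Lambda^{O(1)}$ bits. We assume that $1/\varepsilon\ge2$ is an integer and prove the ratio $1+O(\varepsilon)$.

The proofs use one external fact (see [4] or [2, Lemma 1]). Earliest-deadline-first (EDF) meets deadlines $d_j\ge r_j$ if and only if
$$p(\{j:r_j\ge s,\ d_j\le t\})\le t-s\qquad\text{for all }s\le t.$$

## 2. The local problem

A *local instance* has numbers $\beta_1,\dots,\beta_K$ and jobs $1,\dots,N$. Job $j$ has an integer size $p_j\in[1,2^\Lambda]$, a positive rational weight $w_j$, and a number $r_j$. It also has a *base level* $\ell_j\in\{1,\dots,K\}$ and prices
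$$c_j(\ell_j)=0,\qquad 1\le c_j(\ell_j+1)\le\dots\le c_j(K+1)\le\kappa.$$
The jobs form at most $g$ *groups* of consecutive indices. Jobs in one group have the same base level and the same prices.

An *assignment* gives each job a level $a_j\in\{\ell_j,\dots,K+1\}$ and has *cost* $\sum_j w_jc_j(a_j)$. Job $j$ is *promoted* if $a_j>\ell_j$. Put
$$y_i(m)=\beta_i-p(\{j\le m:a_j\le i\}).$$
The assignment is *feasible* if $y_i(m)\ge r_m$ for all $m$ and all $\ell_m\le i\le K$. Its *value* is $\min_i y_i(N)$.

Informally, level $i\le K$ means deadline $\beta_i$, level $K+1$ means no deadline, and the value is the latest time at which the machine may start. Raising a level never hurts feasibility or value.

A *$\mu$-solver* receives a local instance and a budget $B>0$. It returns either nothing or a feasible assignment of cost at most $\mu B$. If feasible assignments of cost at most $B$ exist, it must return an assignment whose value is at least the value of each of them.

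**Theorem 2.**

(a) There is a fast $2K$-solver, with parameter $K$.

(b) There is a fast $(1+\varepsilon)$-solver, with parameters $K,g,\kappa,\varepsilon$.

## 3. Theorem 2 implies Theorem 1

If $\alpha\ge\Lambda/\varepsilon$, then $\max_jF_j\le\|F\|_\alpha\le(1+\varepsilon)\max_jF_j$. We may therefore assume $\alpha\le\Lambda/\varepsilon$.

Let $\mathrm{OPT}$ be the minimum of $\sum_jw_jF_j^\alpha$. Number the jobs so that $r_1\ge\dots\ge r_n$, and put
$$T=r_1+\sum_jp_j,\qquad q=1/\varepsilon,\qquad h=4q(q+1),\qquad K=2^h.$$

### 3.1 Grids and labelings

A *grid* is specified by $\sigma\in\{0,\dots,h-1\}$ and $z\in\{0,\dots,K-2\}$. Its cell lengths are $\lambda=2^\sigma K^k$ for $-2\le k\le k_1$, where $k_1$ is least with $K^{k_1}>T$. The cells of length $\lambda$ are the half-open intervals between consecutive points of $\lambda(\mathbb Z+\frac z{K-1})$. Since $\frac{Kz}{K-1}=z+\frac z{K-1}$, each cell of non-minimal length splits into $K$ children.

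Keep the at most two longest cells that meet $[0,T]$, together with their descendants. This forest has $H=O(\Lambda)$ layers, and its leaves have length less than $1/(q+1)$.

For a cell $C=[s_C,e_C)$ put $o_C=s_C-q|C|$. This number is negative at the roots and increases from parent to child.

Let $C$ have children $D_1,\dots,D_K$ from left to right, each of length $\lambda$. The local instance at $C$ contains the jobs with $o_C\le r_j<o_{D_K}$, in their global order. Let $\bar r_j$ be $r_j$ rounded down to a point of $\lambda(\mathbb Z+\frac z{K-1})$. Job $j$ gets local weight $w_j\lambda^\alpha$, base level $\ell_j=\min\{i:r_j<o_{D_i}\}$, and prices
$$c_j(a)=\big((e_{D_{a-1}}-\bar r_j)/\lambda\big)^\alpha\qquad(a>\ell_j).$$
A promoted job thus pays $w_j(e_{D_{a_j-1}}-\bar r_j)^\alpha$. Grouping jobs by $\bar r_j$ gives at most $g=(q+1)K$ groups, with nonzero prices in $[1,g^\alpha]$.

For non-integral $\alpha$, replace $\lambda^\alpha$ and the prices by rational upper approximations within a factor $1+\varepsilon$, keeping the prices monotone. This raises payments by a factor of at most $(1+\varepsilon)^2$, and we suppress it below.

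Say that $D_i$ is *responsible* for $j$ if $o_C\le r_j<o_{D_i}$. Because $o$ increases down the forest, the cells responsible for $j$ are disjoint. Their union consists of the leaves $Z$ with $o_Z>r_j$.

A *labeling* chooses an assignment at every internal cell, and its cost is the sum of their costs. Suppose $D_i$ is responsible for $j$, and let $a_j$ be the level of $j$ at the parent of $D_i$. If $a_j>i$, then $j$ *waits in* $D_i$. Otherwise $j$ is *done at* every leaf contained in $D_i$.

Put $\beta(Z)=s_Z$ for each leaf $Z$. At an internal cell $C$, use $\beta_i=\beta(D_i)$ and let $\beta(C)$ be the value of its assignment. The labeling is *feasible* if all its assignments are feasible.

Induction from the leaves gives
$$\beta(C)=\min_{\text{leaves }Z\subseteq C}\Big(s_Z-p(\{j\text{ done at }Z:\ r_j\ge o_C\})\Big).$$
Substitute this for $\beta(D_i)$ in the constraint $y_i(m)\ge r_m$. Every job with $r_j\ge o_{D_i}$ precedes $m$, and every job with $r_j<o_C$ follows $m$. Hence a labeling is feasible if and only if
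$$r_m+p(\{j\le m:j\text{ done at }Z\})\le s_Z\quad\text{for all leaves $Z$ and all $m$ with }r_m<o_Z.\tag{1}$$

**Lemma 3.** A feasible labeling yields a schedule in which $\sum_jw_jF_j^\alpha$ is at most the cost of the labeling.

*Proof.* Let $Z_j$ be the first leaf with $o_{Z_j}>r_j$. It exists because the first such interval of leaf length starts between $r_j$ and $r_j+(q+1)|Z_j|<r_j+1\le T$. By (1) and $p_j\ge1$, job $j$ is not done at $Z_j$. So it waits in a cell containing $Z_j$.

Let $d_j$ be the largest right endpoint of a cell in which $j$ waits. At the parent of that cell, $j$ pays at least $w_j(d_j-r_j)^\alpha$. It remains to show that EDF meets these deadlines.

Let $X=\{j:r_j\ge s,\ d_j\le t\}$ be nonempty, and let $m=\max X$. If $t>T$, then $s+p(X)\le T<t$. Otherwise let $Z$ be the leaf containing $t$. For each $j\in X$, the leaf $Z$ comes after $Z_j$, and $j$ waits in no cell containing $Z$. So $j$ is done at $Z$. Now (1) gives $s+p(X)\le r_m+p(X)\le s_Z\le t$. ∎

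**Lemma 4.** Some grid has a feasible labeling of cost at most $(1+\varepsilon)(1+2\varepsilon)^\alpha\,\mathrm{OPT}$.

*Proof.* Fix an optimal schedule. At each internal cell, let $a_j$ be the least $i\ge\ell_j$ with $r_j+F_j\le s_{D_i}$, or $K+1$ if there is none. The jobs counted in (1) are then processed entirely within $[r_m,s_Z]$, so the labeling is feasible.

Choose the grid uniformly at random and fix a job $j$. Suppose $j$ pays at $C$, and let $D$ be the last child of $C$ in which it waits. Then $q|D|<s_D-r_j<F_j$. The payment is therefore at most
$$w_j(s_D-r_j+2|D|)^\alpha\le(1+2\varepsilon)^\alpha w_j(s_D-r_j)^\alpha.$$
Responsible cells are disjoint, so at most one payment has $r_j+F_j\le e_D$. That payment is at most $(1+2\varepsilon)^\alpha w_jF_j^\alpha$.

In every other payment, $D$ is the last child of $C$. Put $u=e_C-r_j$ and $\lambda=|C|$. Then
$$\frac{\lambda}{K-1}\le\frac{q\lambda}K<u\le M_\lambda:=\min\{F_j,(q+1)\lambda\},$$
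and the payment is at most $(1+2\varepsilon)^\alpha w_jF_j^{\alpha-1}u$.

Fix a power of two $\lambda$. At most $M_\lambda(K-1)/\lambda$ points of $\frac\lambda{K-1}\mathbb Z$ give a value $u$ in this range. Each is the right endpoint of a cell of length $\lambda$ with probability at most $1/(h(K-1))$. The expected sum of the values $u$ is thus at most
$$\frac1h\sum_\lambda\frac{M_\lambda^2}{\lambda}\le\frac{4(q+1)F_j}h=\varepsilon F_j,$$
where we split the sum into two geometric series at $\lambda=F_j/(q+1)$. Summing over $j$ proves the lemma. ∎

### 3.2 Finding a labeling

Let $\alpha_0=(h+1)/\varepsilon$. If $\alpha\ge\alpha_0$, use Theorem 2(a), with $\mu=2K$. Otherwise use Theorem 2(b), with $\mu=1+\varepsilon$ and $\kappa=2g^{\alpha_0}$. In both cases $\mu^{1/\alpha}\le1+\varepsilon$, and the parameters of the solver depend only on $\varepsilon$.

Guess the grid of Lemma 4. Let its labeling have cost $c^*$ and values $\beta^*(C)$. Guess a power of two $U\in[c^*,2c^*]$; there are $O(\alpha\Lambda)$ choices.

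Let $\mathcal C$ be the set of internal cells $C$ for which $[o_C,e_C)$ contains a release date. A release date lies in at most $q+1$ such windows per layer. So both $|\mathcal C|$ and the total number of jobs in all local instances are at most $\nu=(q+1)nH$. At and below a cell $C\notin\mathcal C$ there is nothing to decide, and $\beta(C)=s_C$.

Put $B_0=\varepsilon U/\nu$. The *budgets* are the numbers $B_0(1+\varepsilon)^i\le2U$ with $i\ge0$.

For each $C\in\mathcal C$ we compute a list of feasible labelings of its subtree, stored with pointers. Each entry has a value $\beta(C)$ and a *nominal cost*, which is the sum of the budgets used to build it. A cell outside $\mathcal C$ has a single entry, of nominal cost $0$. To *$\eta$-thin* a list means to keep only an entry of largest value in each range $[B_0(1+\eta)^i,B_0(1+\eta)^{i+1})$ of nominal costs.

Let $\eta_1=\varepsilon/H$ and $\eta_2=\varepsilon/\lceil\log_2\nu\rceil$. Process $\mathcal C$ bottom-up, doing the following at each cell $C$.

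1. Choose as *main child* a child whose subtree has the most cells of $\mathcal C$. Apply $\eta_2$-thinning to the lists of the other children.
2. For every choice of one entry per child and every budget, run the solver and record the resulting labeling, if any.
3. Discard entries of nominal cost above $6U$, and $\eta_1$-thin the list.

**Approximation ratio.** Let $B_C^*$ be the least budget that is at least the cost of the reference labeling at $C$. Then
$$\sum_{C\in\mathcal C}B^*_C\le(1+\varepsilon)c^*+\varepsilon U\le\min\{2U,(1+3\varepsilon)c^*\}.$$
We claim that the list of $C$ has an entry of value at least $\beta^*(C)$ and nominal cost at most
$$\sum_{C'\in\mathcal C,\ C'\subseteq C}B^*_{C'}(1+\eta_1)^{x(C')+1}(1+\eta_2)^{x'(C')}.$$
Here $x(C')$ counts the edges on the path from $C$ to $C'$, and $x'(C')$ counts those leading to non-main children.

We have $x(C')<H$ and $x'(C')\le\log_2\nu$. So each multiplier is at most $e^{2\varepsilon}$, and the displayed bound is below $6U$. The claim follows by induction. Combine the entries promised for the children with the budget $B_C^*$. Increasing the $\beta_i$ keeps the reference assignment feasible and does not decrease its value, so the solver returns value at least $\beta^*(C)$. Each $\eta$-thinning loses a factor of at most $1+\eta$ in nominal cost and nothing in value.

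True cost is at most $\mu$ times nominal cost. Taking the cheapest entry at each root, we obtain a feasible labeling of cost at most $\mu e^{2\varepsilon}(1+3\varepsilon)c^*$. By Lemmas 3 and 4, its schedule has $\|F\|_\alpha\le(1+O(\varepsilon))\,\mathrm{OPT}^{1/\alpha}$.

**Running time.** The main child has $O_\varepsilon(H\log\nu)$ entries. Each other child has $O_\varepsilon(\log^2\nu)$ entries after thinning, and there are $O_\varepsilon(\log\nu)$ budgets. Each cell therefore makes $O_\varepsilon(H\log^{2K}\nu)$ solver calls. The total time is $f(\varepsilon)\,n\Lambda^{O(1)}(\log n\Lambda)^{2K}$.

The second bound in Theorem 1 follows from $(\log_2x)^{2K}\le2^{K^2}\,2^{(\log_2\log_2x)^2}$. It remains to prove Theorem 2.

## 4. One-dimensional covering

A *prefix-cover instance* has items $I\subseteq\{1,\dots,N\}$, with sizes and weights as in Section 2, and demands $E(1),\dots,E(N)$. A set $A\subseteq I$ *covers* position $m$ if $p(A[m])\ge E(m)$. Let $\mathrm{reach}(A)$ be the first position that $A$ does not cover. If there is none, put $\mathrm{reach}(A)=N+1$ and call $A$ a *cover*.

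**Lemma 5.** Given $B>0$ and $\delta\in(0,1]$, a fast algorithm with parameter $\delta$ finds $G\subseteq I$ with $w(G)\le(1+\delta)B$ and the following property. Every $A\subseteq I$ with $w(A)\le B$ has $\mathrm{reach}(A)\le\mathrm{reach}(G)$, and if $A$ is a cover then also $p(A)\le p(G)$.

*Proof.* It suffices to give a test that either finds a cover of weight at most $(1+\delta)B$ or correctly reports that no cover has weight at most $B$. Indeed, run a binary search on the number of initial demands that are enforced. If the test succeeds with all demands, run a binary search on an additional integer demand at position $N$. A success next to a failure gives the required set.

We give a test with error $O(\delta)$ for $\delta\le1/2$, which suffices after rescaling $\delta$. Delete the items of weight above $B$. Take all items of weight at most $\delta B/N$, and reduce the demands accordingly.

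The remaining densities lie within a factor $N2^\Lambda/\delta$ of each other. Divide them into $S=O_\delta(\Lambda)$ classes, each spanning a factor $1+\delta$, numbered by increasing density. Put $\tau=\delta B/S$, and call an item *small* if its weight is at most $\tau$. Call a set *monotone* if there are thresholds $1\le k_1\le\dots\le k_N\le S+1$ such that it contains a small item $j$ exactly when the class of $j$ is at least $k_j$.

*Claim.* For every $A$ there is a monotone $A'$ with $p(A'[m])\ge p(A[m])$ for all $m$ and $w(A')\le(1+\delta)w(A)+\delta B$.

To prove this, keep the non-small items of $A$. Let $A^k$ be the set of small items of $A$ in class $k$. Start with empty sets $X_1,\dots,X_S$ and threshold $k=1$, and scan the positions as follows.

- Before each position, increase $k$ while $k\le S$ and $p(X_k)\ge p(A^k)$.
- If the position holds a small item of class $k'\ge k$, select it. Put it in $X_{k'}$ if it belongs to $A$, and in $X_k$ otherwise.

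At every moment, each class $k'$ below the threshold has $p(X_{k'})\ge p(A^{k'})$. For each other class, $X_{k'}$ contains all items of $A^{k'}$ scanned so far. This proves the prefix inequalities.

Just before the last item entered $X_k$, we had $p(X_k)<p(A^k)$. All items of $X_k$ have class at least $k$. Hence $w(X_k)\le(1+\delta)w(A^k)+\tau$. Summing over $k$ proves the claim.

We now search over monotone sets. Put $u=\delta\tau$. Let $W_k(j)$ be the total weight of the small items of class at least $k$ in positions up to $j$. Charge $\lfloor w_j/u\rfloor$ for selecting a non-small item $j$. For a small item $j$ under threshold $k$, charge
$$\lfloor W_k(j)/u\rfloor-\lfloor W_k(j-1)/u\rfloor.$$
These charges telescope while the threshold is constant. So $u$ times the total charge of a monotone set $A'$ lies between $(1-\delta)w(A')-\delta B$ and $w(A')+\delta B$.

For each position, threshold and total charge at most $(1+3\delta)B/u$, store a partial solution of largest size that covers all positions so far. This dynamic program has $O(NS^2/\delta^2)$ states and $O(S)$ transitions per state. By the claim, it finds a cover whenever one of weight at most $B$ exists. Every cover it finds has weight at most $(1+O(\delta))B$. ∎

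The next lemma says that, for a small extra weight, the reach of an unknown solution can be rounded up to one of a few known positions.

**Lemma 6.** Suppose all items have weight at most $\theta\le B$. A fast algorithm with parameter $B/\theta$ finds a set $X\subseteq\{1,\dots,N+1\}$ of size $O((B/\theta)^3)$ with the following property. For every $A\subseteq I$ with $w(A)\le B$, there are $x\in X$ and $A'$ with $A\subseteq A'\subseteq I$ such that
$$w(A'\setminus A)\le5\theta,\qquad \mathrm{reach}(A)\le x\le\mathrm{reach}(A').$$

*Proof.* Compute $G$ by Lemma 5 with $\delta=1$, so that $w(G)\le2B$. Cut the positions before $\mathrm{reach}(G)$ into $O(B/\theta)$ intervals, each containing weight at most $2\theta$ of $G$. Separately, sort $G$ by nonincreasing density and chunk it at scale $\theta$.

The set $X$ contains $\mathrm{reach}(G)$. It also contains one position for every interval $[u,v]$, every number $\rho$ that is the least density in a chunk, and every integer $0\le k\le\lceil2B/\theta\rceil$. This position is the first $m\in[u,v]$ with
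$$p(G[m])-k\rho\theta<E(m),$$
or $v+1$ if there is none. The choice $k=0$ gives $v+1$. (If $G$ is empty, we put $v+1$ in $X$ directly.)

Let $z=\mathrm{reach}(A)$. If $z=\mathrm{reach}(G)$, take $A'=A$. Otherwise $z$ lies in one of the intervals $[u,v]$.

Put $M=(G\setminus A)[u-1]$. If $w(M)<\theta$, let $R=M$. Otherwise let $R$ be the intersection of $M$ with the shortest initial union of chunks for which this intersection has weight at least $\theta$, and let $\rho$ be the least density in the last of these chunks. In both cases $w(R)\le3\theta$. Define
$$A'=A\cup R\cup(G\cap[u,v]),\qquad \Delta=p(M)-p((A\setminus G)[z-1]).$$
Then $w(A'\setminus A)\le5\theta$, and
$$\begin{aligned}p(G[m])-p(A[m])&\ge\Delta&&(u\le m<z),\\ p(G[m])-p(A'[m])&\le\Delta-p(R)&&(z\le m\le v).\end{aligned}\tag{2}$$

If $\Delta\le p(R)$, then $A'$ covers $[z,v]$ because $G$ does, and $x=v+1$ works.

Otherwise $R\ne M$. Hence $p(R)\ge\rho\theta$ and $0<\Delta-p(R)\le p(M\setminus R)\le2B\rho$. So some permitted $k$ satisfies
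$$\Delta-p(R)\le k\rho\theta\le\Delta.$$
Let $x$ be the corresponding position. The first line of (2) gives $x\ge z$. The second shows that $A'$ covers every position in $[z,x)$. ∎

### The local problem as $K$ covering problems

For a local instance and an assignment $a$, put
$$I_i=\{j:\ell_j\le i\},\qquad A_i=\{j\in I_i:a_j>i\}.$$
Let $E_i(m)=r_m+p(I_i[m])-\beta_i$ for $m\in I_i$, and $E_i(m)=0$ otherwise. Then $a$ is feasible exactly when each $A_i$ is a cover for the demands $E_i$. Its value is $\min_i\big(\beta_i-p(I_i)+p(A_i)\big)$.

*Proof of Theorem 2(a).* For each $i$, apply Lemma 5 with $\delta=1$, items $I_i$, demands $E_i$ and weights $w_jc_j(i+1)$. Call the result $G_i$. If some $G_i$ is not a cover, return nothing. Otherwise give $j$ level $1+\max\{i:j\in G_i\}$, or $\ell_j$ if it lies in no $G_i$. This assignment is feasible and costs at most $2KB$.

For any feasible assignment of cost at most $B$, the set $A_i$ has weight at most $B$ in the $i$-th instance. So each $G_i$ is then a cover with $p(G_i)\ge p(A_i)$, which gives the required value. ∎

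## 5. Blocks of light jobs

A *state* is a nondecreasing vector $Y=(Y_1,\dots,Y_K)$. States are compared coordinatewise. A job of size $p$ and level $a\le K$ changes the state to
$$Y_i'=\begin{cases}Y_i-p,&i\ge a,\\ \min\{Y_i,\,Y_a-p\},&i<a.\end{cases}\tag{3}$$
A job of level $K+1$ leaves the state unchanged. The new state is monotone in both $Y$ and $a$.

Start from $Y_i=\min_{i'\ge i}\beta_{i'}$. By induction, coordinate $i$ after $m$ jobs is $\min_{i'\ge i}y_{i'}(m)$. Thus an assignment is feasible exactly when, after each job $m$, coordinate $\ell_m$ is at least $r_m$. Its value is the first coordinate of the final state.

A *block* is a run of consecutive jobs from one group. An assignment of a block is *feasible from $Y$* if this condition holds throughout the block when we start in state $Y$.

**Lemma 7.** For $\delta\in(0,1]$ there is $\Gamma=\Gamma(K,\kappa,\delta)$ with the following property. Suppose we are given a block, a state $Y$, a number $W>0$, and a set of *movable* jobs in the block, each of weight at most $W/\Gamma$. A fast algorithm with parameters $K,\kappa,\delta$ lists at most $f(K,\kappa,\delta)$ assignments of the block, all feasible from $Y$.

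Let $a$ be any assignment that is feasible from $Y$ and promotes only movable jobs, of total weight at most $W$. Then some listed assignment has final state at least that of $a$ and cost at most $\mathrm{cost}(a)+\delta W$.

*Proof.* Assume there is a movable job, since otherwise there is only one assignment to consider. Let $\ell$ be the base level and $c$ the price function of the block. Put $\eta=\delta/(16K\kappa)$ and $\omega=W/\Gamma$. The value $\Gamma\ge1/\eta$ is fixed in Step 2. All job sets below are subsets of the block.

For $\ell<i\le K$ let $\gamma_i=Y_i-Y_{i-1}$. Say that an assignment *fits* if, for each such $i$, its level-$i$ jobs have total size at most $\gamma_i$.

For a fitting assignment, coordinate $i\ge\ell$ after job $m$ is simply $Y_i-p(\{j\le m:a_j\le i\})$. A coordinate $i<\ell$ is the minimum of $Y_i$ and coordinate $\ell$. Feasibility therefore reduces to
$$Y_\ell-p(\{j\le m:a_j=\ell\})\ge r_m\quad\text{for all $m$ in the block},\tag{4}$$
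which is a single prefix-cover condition on the promoted set. The final state is a nondecreasing function of the numbers $p(\{j:a_j>i\})$ for $\ell\le i\le K$.

Starting from $a$, we construct a fitting assignment that is determined by a bounded number of guesses.

**Step 1: make $a$ fit.** Scan the jobs in order. While the current job has a level $i\in(\ell,K]$ and coordinates $i-1$ and $i$ of the current state are equal, lower its level to $i-1$. By (3), this does not change the next state, and it does not increase the cost.

Now every job of level $i\in(\ell,K]$ meets a positive gap between coordinates $i-1$ and $i$. By (3), this gap never grows, and a level-$i$ job of size $p$ changes it from $\gamma$ to $\max\{0,\gamma-p\}$. So the level-$i$ jobs other than the last have total size at most $\gamma_i$.

For each such $i$, raise the last level-$i$ job, if there is one, to level $K+1$. Call the result $a$ again. It fits, is feasible, has no smaller final state, and promotes weight at most $W$. The cost has grown by at most $K\kappa\eta W$.

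**Step 2: identify the relevant densities.** Sort the movable jobs by nonincreasing density and chunk them at scale $\eta W$. For $\ell\le i\le K$, let $T_i$ be the shortest initial union of chunks for which
$$R_i=\{j\in T_i:a_j\le i\}$$
has weight at least $\eta W$. If there is none, let $T_i$ consist of all movable jobs, and define $R_i$ by the same formula.

Then $w(R_i)\le3\eta W$ and $w(T_i)\le W+3\eta W$. So $T_i$ has at most $1/\eta+4$ chunks, and we can guess it. Let $\rho_i$ be the least density in $T_i$.

Partition the movable jobs into density classes $[(1+\eta)^k,(1+\eta)^{k+1})$. Call a class, and its jobs, *special* if its range meets one of the intervals
$$[\eta\rho_i,\ \rho_i]\quad(\ell\le i\le K),\qquad \Big[\frac{\eta\gamma_i}{5\kappa W},\ \frac{\gamma_i}{\eta W}\Big]\quad(\ell<i\le K,\ \gamma_i>0).$$
There are at most $s=O(K\eta^{-1}\log(\kappa/\eta))$ special classes. Set $\Gamma=\lceil s/\eta\rceil$. The other movable jobs are *ordinary*. An ordinary job is *forced* if it lies in some $T_i$.

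For an ordinary job $j$, let $b_j$ be the least level $b\in(\ell,K+1]$ such that

- $b>i$ whenever $j\in T_i$, and
- either $b=K+1$ or $p_j/w_j<\eta\gamma_b/(5\kappa W)$.

The algorithm can compute all of these objects from the sets $T_i$.

Obtain $a'$ from $a$ by raising two kinds of jobs to level $K+1$: all jobs of $\bigcup_iR_i$, and, for $\ell<i\le K$, all level-$i$ jobs of density above $\gamma_i/(\eta W)$. Since $a$ fits, the jobs of the second kind weigh at most $\eta W$ for each $i$. So $a'$ fits, is feasible, promotes weight at most $2W$, and costs at most $4K\kappa\eta W$ more than $a$.

Every forced job is promoted in $a'$. Every ordinary job $j$ promoted in $a'$ has $a'_j\ge b_j$, because $a_j'$ satisfies both conditions above. The first holds because $R_i$ was raised. For the second, if $a_j'=i\le K$, then $\gamma_i>0$ and the density of $j$ is at most $\gamma_i/(\eta W)$. As $j$ is not special, its density is below $\eta\gamma_i/(5\kappa W)$.

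Moreover, for $\ell\le i\le K$,
$$p(\{j:a_j'>i,\text{ and $j$ is special or in }T_i\})\ \ge\ p(\{j:a_j>i\}).\tag{5}$$
To see this, note that the left set contains $R_i$, which is disjoint from the right set. The only members of the right set that it omits are ordinary jobs outside $T_i$. If such jobs exist, then $w(R_i)\ge\eta W$. They have density below $\eta\rho_i$ and total weight at most $W$, so their total size is at most $\eta\rho_iW\le p(R_i)$.

**Step 3: assign the special jobs.** Fix a special class $Q$, ordered by index. Let $V_i$ be the weight of its jobs at level $i$ in $a'$, and let $V=\sum_{i>\ell}V_i$. Guess the integers $\lceil(1+\eta)V/\omega\rceil$ and $\lfloor(1-2\eta)V_i/\omega\rfloor$ for $\ell<i\le K$. Each is $O(\Gamma)$.

Promote the shortest initial segment of $Q$ of weight at least $\omega\lceil(1+\eta)V/\omega\rceil$, or all of $Q$ if there is none. Its weight lies between $V$ and $(1+\eta)V+2\omega$. For $i=\ell+1,\dots,K$ in turn, give level $i$ to the longest run of next jobs of this segment with weight at most $\omega\lfloor(1-2\eta)V_i/\omega\rfloor$. Give the rest of the segment level $K+1$.

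Densities in $Q$ differ by a factor of at most $1+\eta$. Comparing the new assignment of $Q$ with $a'$ gives the following.

- **(i)** The promoted size does not decrease in any prefix. Either the segment contains all jobs of $Q$ in that prefix, or it lies inside the prefix and has weight at least $(1+\eta)V$.
- **(ii)** For $\ell<i\le K$, the size at level $i$ is at most $(1+\eta)(1-2\eta)\le1-\eta$ times its old value.
- **(iii)** By (i) and (ii), the total size at levels above $i$ does not decrease, for each $\ell\le i\le K$.
- **(iv)** For $\ell<i\le K$, the weight at level $i$ lies between $(1-2\eta)V_i-2\omega$ and $V_i$. So the weight at level $K+1$ grows by at most $3\eta V+2K\omega$.

By (iv), the cost over all special classes grows by at most $6\kappa\eta W+2K\kappa s\omega\le8K\kappa\eta W$.

**Step 4: assign the ordinary jobs.** Give every forced job $j$ level $b_j$. Each remaining ordinary job will either stay at level $\ell$ or receive level $b_j$. Condition (4) is now a prefix-cover instance on these remaining jobs, to which we give weights $w_jc(b_j)$.

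By (i), the remaining jobs that $a'$ promotes form a cover. These jobs are also promoted by $a$, so this cover has weight at most $\kappa W$. Guess the least positive multiple $B'$ of $\eta W$ that is at least its weight. Lemma 5 with accuracy $\eta$ finds a cover of weight at most $(1+\eta)B'\le3\kappa W$. Give its jobs their levels $b_j$, and call the complete assignment $a''$.

Since $b_j\le a_j'$ for the ordinary jobs promoted in $a'$, the ordinary jobs cost at most $\eta W+\eta B'\le3\kappa\eta W$ more in $a''$ than in $a'$.

The ordinary jobs promoted in $a''$ have total weight at most $2W+3\kappa W\le5\kappa W$. By the definition of $b_j$, those at a level $i\le K$ have total size at most $\eta\gamma_i$. By (ii), the special jobs at that level have total size at most $(1-\eta)\gamma_i$. Hence $a''$ fits. It satisfies (4), so it is feasible.

Every ordinary job in $T_i$ has level above $i$ in $a''$. Together with (iii) and (5), this gives
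$$p(\{j:a_j''>i\})\ge p(\{j:a_j>i\})\qquad(\ell\le i\le K).$$
So the final state of $a''$ is at least that of $a$. The four steps increase the cost by at most $(1+4+8+3)K\kappa\eta W=\delta W$.

The number of guesses depends only on $K,\kappa,\delta$. Each guess requires sorting, scanning and one call to Lemma 5. List the feasible assignments obtained. ∎

## 6. Proof of Theorem 2(b)

Let $\delta=\varepsilon/7$, take $\Gamma$ from Lemma 7, and put $\xi=\min\{1/\Gamma,\ \delta/(5K\kappa)\}$. Suppose there is a feasible assignment of cost at most $B$, and let $a$ be one of maximum value. Its promoted jobs have total weight at most $B$.

### Choosing a weight threshold

Let $\theta_k=2^{-k}B$, and let $t_k$ be the number of promoted jobs of weight above $\theta_k$. A job of weight $w$ contributes at most $2w$ to $\sum_k\theta_kt_k$, so this sum is at most $2B$.

Consider the $\lceil4/\xi\rceil$ consecutive indices starting at $\lceil\log_2(2g/\xi)\rceil$. All of them have $\theta_kg\le\xi B/2$, and at least one has $\theta_kt_k\le\xi B/2$. Guess such a $\theta=\theta_k$ and $t=t_k$. Then
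$$\theta(t+g)\le\xi B.\tag{6}$$
Both $B/\theta$ and $t$ are bounded in terms of $K,g,\kappa,\varepsilon$.

Call a job *light* if $w_j\le\theta$, and *heavy* otherwise. The *type* of a heavy job of weight at most $B$ consists of its group and the integer $\lfloor\log_{1+\delta}(w_j/\theta)\rfloor$. The number of types is bounded in terms of the parameters.

### Phase 1: fixing the promoted heavy jobs

There are $t$ rounds. In each, the algorithm *fixes* one heavy job at a promoted level, and the analysis modifies $a$. We maintain these invariants.

- The assignment $a$ is feasible, and its value has not decreased.
- It promotes exactly $t$ heavy jobs, including all fixed jobs at their fixed levels.
- Each round adds at most $5K\theta$ to the promoted light weight. By (6), this weight stays at most $2B$.

In a round, let $j_0$ be the first promoted heavy job that is not yet fixed. For each $i$, consider the prefix-cover instance whose items are the light jobs of $I_i$. Its demand at $m$ is $E_i(m)$ minus the total size of the fixed jobs in $A_i[m]$. The algorithm knows this instance. It computes the set $X_i$ of Lemma 6, using the weight bound $2B$.

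By the choice of $j_0$, the light part of $A_i$ has reach at least $j_0$ in this instance. Lemma 6 gives $x_i\in X_i$ with $x_i\ge j_0$, and light jobs of total weight at most $5\theta$ whose addition makes the reach at least $x_i$.

In $a$, raise all these light jobs, for all $i$, to level $K+1$. Put $x=\min_ix_i$. For every $i$, all demands before position $x$ are now met by light and fixed jobs alone.

The algorithm guesses $x\in\bigcup_iX_i$ and the type of $j_0$. Let $j_1$ be a job of largest size among the unfixed jobs of this type in positions at most $x$. Since $j_0$ is a candidate, $p_{j_1}\ge p_{j_0}$.

If $j_1$ is not promoted in $a$, exchange the levels of $j_0$ and $j_1$. This is allowed because they are in the same group. Demands before $x$ remain covered. Every other prefix contains both jobs, so its size in each $A_i$ does not decrease. Neither does $p(A_i)$. Feasibility is therefore preserved, and the value does not decrease.

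In either case $j_1$ is now promoted. The algorithm guesses its level and fixes it. The invariants hold.

Each exchange replaces an originally promoted job by a job at most $1+\delta$ times as heavy, which is then fixed. So after $t$ rounds, by (6),
$$\mathrm{cost}(a)\le(1+\delta)B+5K\kappa\theta t\le(1+2\delta)B.$$

### Phase 2: assigning the remaining jobs

The fixed jobs and the group boundaries cut the other jobs into at most $t+g$ blocks. Within these blocks, $a$ promotes only light jobs. Declare the light jobs movable.

For each block, guess the least $W\in\{\Gamma\theta,2\Gamma\theta,4\Gamma\theta,\dots\}$ that is at least the weight promoted there. By (6), these numbers sum to at most $4B+(t+g)\Gamma\theta\le5B$.

Process the blocks and fixed jobs in order, maintaining the state. At a fixed job, update the state according to its level. At a block, apply Lemma 7 to the current state and guess a member of the list.

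Along some sequence of guesses, our state is always at least the state of $a$. Indeed, suppose this holds at the start of a block. By monotonicity, the restriction of $a$ to the block is feasible from our state, and from there it ends in a state at least that of $a$. Lemma 7 supplies a listed assignment that does at least as well, at extra cost at most $\delta W$. At a fixed job, monotonicity preserves both the comparison and feasibility.

This sequence of guesses gives a feasible assignment of value at least that of $a$ and cost at most
$$(1+2\delta)B+5\delta B=(1+\varepsilon)B.$$

The solver tries all guesses. Among the resulting feasible assignments of cost at most $(1+\varepsilon)B$, it returns one of maximum value, or nothing if there is none. The number of guesses and subroutine calls depends only on $K,g,\kappa,\varepsilon$, and each call is fast. This proves Theorem 2(b), and with it Theorem 1. ∎
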